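\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{mainlem}{Main Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sr}{\mathcal}
\newcommand{\del}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pair}[1]{\langle #1\rangle}

\title{On the existence of generalized complex structures in dimension six}
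\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A manifold with a generalized complex structure is almost complex. We prove the converse for closed manifolds of dimension six: every closed almost complex 6-manifold, whatever its fundamental group, has a generalized complex structure, twisted by some closed 3-form.

On a dense open set the structure comes from a family of symplectic 4-manifolds over an elliptic curve, whose periods vary harmonically. We start from a folded Lefschetz fibration, turn its critical points of both chiralities into holomorphic Poisson singularities, and close up the family using two compact leaves and a number of Mumford degenerations. The $s$-cobordism theorem identifies the result with the given manifold.
\end{abstract}

\maketitle

\section{Existence of generalized complex structures}

\begin{defn}[Hitchin \cite{Hitchin}, Gualtieri \cite{Gualtieri}]
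Let $H$ be a closed real 3-form on a manifold $M^{2n}$. A \emph{generalized complex structure with curvature $H$} is a line subbundle of $\wedge^\bullet T^*_\C M$ with two properties. At each point it is spanned by a form $e^{B+i\omega}\wedge\Omega$, where $B$ and $\omega$ are real 2-forms, $\Omega$ is a decomposable complex $k$-form and $\Omega\wedge\bar\Omega\wedge\omega^{n-k}\neq0$. Its local generators $\rho$ satisfy
$$d\rho+H\wedge\rho=\iota_X\rho+\xi\wedge\rho$$
for some complex vector field $X$ and 1-form $\xi$. The integer $k$ is the \emph{type} at the given point.
\end{defn}

\begin{example}
Symplectic structures have type 0 and complex structures have type $n$. If $\Theta$ is a holomorphic volume form on a threefold and $z$ is a holomorphic function, then $dz+\Theta$ is a generalized complex structure. It has type 3 at the critical points of $z$ and type 1 elsewhere.
\end{example}

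Every generalized complex manifold is almost complex \cite{Gualtieri}. Bailey \cite{Bailey} settled the local classification, showing that every such structure is locally the product of a symplectic structure and a holomorphic Poisson structure. The basic global question is which closed almost complex manifolds can be assembled from these pieces.

Most earlier work concerns dimension four. Cavalcanti and Gualtieri \cite{CG1,CG2} used torus surgery to produce examples which are neither complex nor symplectic, and many more followed \cite{Torres,GotoHayano}. In the other direction, Cavalcanti and Wensink \cite{CW} recently found almost complex 4-manifolds with no generalized complex structure which is stable or of constant type. In higher dimensions the literature provides particular families of examples, such as those in \cite{CG3}. To these one may now add the complex structures on $S^6$ announced by Alp\"oge (see \cite{Engel}), and related ones \cite{GFL,Wang}. We answer the question in dimension six.

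\begin{mainthm}
Every closed almost complex 6-manifold admits a generalized complex structure, for some curvature $H$. It may be chosen to have type 1 outside a finite union of points, 2-spheres and 2-tori.
\end{mainthm}

Since $W_3$ is the only obstruction to an almost complex structure on an oriented 6-manifold, we obtain:

\begin{cor}
A closed 6-manifold admits a generalized complex structure if and only if it is orientable and $W_3=0$.
\end{cor}

Thus, for example, every closed spin hyperbolic 6-manifold is generalized complex, as is every product of a closed oriented 4-manifold with a closed oriented surface.

\begin{rem}
We prescribe the smooth manifold. We do not prescribe the class of $H$ or the homotopy class of the almost complex structure. If $b_3=0$, a $B$-transform makes $H$ vanish.
\end{rem}

We deduce the Main Theorem in Section \ref{final section} from the following statement, whose proof occupies the sections before it.

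\begin{mainlem}
Let $M$ be a closed connected 6-manifold with a folded Weinstein Lefschetz fibration. Then $M$ contains finitely many disjoint subsets, each a ball or a tubular neighbourhood of a null-homotopic 2-sphere, with the following property. After each ball is replaced by a suitable contractible manifold, and each tubular neighbourhood is reglued by a suitable diffeomorphism of its boundary, the resulting manifold has a generalized complex structure as in the Main Theorem.
\end{mainlem}

\subsection{Folded Lefschetz fibrations}\label{folded section}

Our starting point is a theorem of Breen, which rests on convex hypersurface theory and on \cite{GP,BHH}.

\begin{thm}[Breen {\cite[Theorem 1.8]{Breen}}]\label{Breen}
Every closed oriented stably almost complex manifold of dimension $2n\geq4$ has a \emph{folded Weinstein Lefschetz fibration}. That is, it is obtained from two Weinstein Lefschetz fibrations over the disc, with the same fibre $P$ and symplectically isotopic monodromies, by identifying their boundary open books.
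\end{thm}

The two discs form a sphere, and $M$ is the union of a fibration over this sphere with $\del P\times D^3$. We remove the latter piece together with the part over a small disc of regular values. This gives
$$M=M^\circ\cup(P\times D^2),$$
where $M^\circ\to D^2$ is a family of exact symplectic manifolds, identified with $P\times D^2$ near its whole boundary. Its critical points are of Lefschetz type, for one or the other orientation of the base. For us $P$ has dimension four.

\begin{example}\label{sphere example}
Two copies of the standard Lefschetz fibration on the ball give $M=S^6$, with $P$ a disc bundle in $T^*S^2$. Replacing $P\times D^2$ by $(S^6)^\circ\cong D^3\times S^3$ is a surgery on the zero section.
\end{example}

\subsection{Outline of the proof of the Main Lemma}

A family of symplectic manifolds over a complex curve is generalized complex when its periods are harmonic \cite[Chapter 3]{Bailey}. In Section \ref{family section} we give a relative form of this criterion over an elliptic curve $E$, and a way of closing up families with noncompact fibres.

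We would like to place $M^\circ$ over a small disc in $E$. There are three difficulties.

First, $M^\circ$ has critical points of the wrong chirality. But a four-dimensional Dehn twist becomes equivalent to its inverse once the vanishing sphere is allowed to have nonzero area. So critical points of either chirality can be made holomorphic (Section \ref{singular section}), provided this area vanishes to order exactly $\frac12$ at the critical value.

Second, extending the family over $E$ creates unwanted topology. In Section \ref{model section} we enlarge the fibre, and choose the monodromy around $E$ so that the unwanted cells cancel against new ones. Mumford degenerations supply the Euler characteristic which this requires. In Section \ref{topology section} we show that the total space is exactly $M$.

Third, we must find harmonic periods which vanish to the right order. This is a linear elliptic problem, with two free parameters coming from the ends of the fibres. We solve it in Section \ref{harmonic section} by moving the critical values. Section \ref{assembly section} puts the pieces together.

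\section{Symplectic families over an elliptic curve}\label{family section}

\begin{notn}
Let $S^1=\R/\Z$ and $E=\C/(\Z+i\Z)$. We write $z=t_1+it_2$, $\vol=dt_1\wedge dt_2$ and $\Delta=\del_1^2+\del_2^2$. Cohomology has real coefficients. For a compact manifold with boundary, ``compactly supported'' means vanishing near the boundary.
\end{notn}

\subsection{The obstruction}

\begin{defn}
Let $z:\sr X\to E$ be a submersion. A \emph{pair} on $\sr X$ consists of a real 2-form $\omega$ and a real 3-form $H$ such that
$$dz\wedge(H+i\,d\omega)=0.$$
It is \emph{closed} if $dH=0$. If $\sr X=Q\times E$ and $\omega$ is the pullback of a closed form on $Q$, we call $(\omega,0)$ the \emph{product pair}.
\end{defn}

If a pair is closed and $\omega$ is nondegenerate on the fibres, then $dz\wedge e^{i\omega}$ is a generalized complex structure with curvature $H$. Any $\omega$ which is closed on the fibres belongs to a pair. Indeed, if $d\omega=dt_1\wedge\psi_1+dt_2\wedge\psi_2$, the possibilities for $H$ are
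\begin{equation}\label{H formula}
H=dt_1\wedge\psi_2-dt_2\wedge\psi_1+\vol\wedge\alpha,
\end{equation}
with $\alpha$ an arbitrary 1-form. If $\Xi$ is a complex 2-form divisible by $dz$, then
\begin{equation}\label{gauge}
(\omega+\Im\Xi,\;H+d\Re\Xi)
\end{equation}
is another pair, whose spinor is the $B$-transform of the old one by $-\Re\Xi$. Every real 2-form which vanishes on the fibres is of the form $\Im\Xi$.

Suppose now that $\sr X$ is a bundle over an open subset of $E$, whose fibre $F$ is a compact manifold with boundary. Suppose we are given a fibrewise closed form $\omega$ and, near the boundary of the fibres, a closed pair extending it. Extend these to a pair on $\sr X$. Since $dH$ is real and $dz\wedge dH=0$, we have $dH=\vol\wedge o$, where $o$ is fibrewise closed and compactly supported. The \emph{obstruction} is the section $\sr O=[o]$ of the flat bundle with fibre $H^2_c(F)$.

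\begin{lem}\label{obstruction}
The obstruction is independent of the extension, and is linear in the data. Its image in $H^2(F)$ is $-\Delta[\omega]$. If the boundary pair is zero and $\omega$ has class $h\in H^2_c(F)$, then $\sr O=-\Delta h$.

If $\sr O=0$, the pair may be chosen closed. It need not be changed over a closed subset of the base near which it is already closed.
\end{lem}

\begin{proof}
The change \eqref{gauge} does not affect $dH$, and changing $\alpha$ in \eqref{H formula} adds $d\alpha$ to $o$. This proves independence. It also proves the last two statements, since compactly supported primitives may be chosen smoothly in the base. In a local trivialization we may take $\psi_i=\del_i\omega$ and $\alpha=0$, and then $o=-\Delta\omega$. This gives both formulas.
\end{proof}

\begin{rem}\label{gluing}
We will extend structures from a dense open set $X^\circ\subset X$ as follows. Suppose $X$ is covered by open sets $U_i$, with real 2-forms $B_i$ on $U_i\cap X^\circ$, such that the $B_i$-transform of the structure extends over $U_i$ and each $B_i-B_j$ is smooth on $U_i\cap U_j$. If $\chi_i$ is a partition of unity, then the transform by $\sum\chi_iB_i$ extends over $X$. ``Extends'' is always meant in this sense.
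\end{rem}

\subsection{Closing up the ends}

\begin{defn}
A symplectic 4-manifold $(Q,\omega)$ has \emph{flat ends} if it contains two subsets $Q_\pm=N_\pm\times[0,\infty)$, with coordinates $s_\pm$ on the half-lines, on which
$$\omega=\omega_\pm+ds_\pm\wedge\alpha_\pm$$
for closed forms $\omega_\pm,\alpha_\pm$ on $N_\pm$. We require $Q_+\cap Q_-$ to be a union of \emph{corners} $T^2\times[0,\infty)^2$, on which
$$\omega=\omega_T+ds_+\wedge\alpha_++ds_-\wedge\alpha_-$$
with $\omega_T$ and $\alpha_\pm$ constant forms on $T^2$.
\end{defn}

The next lemma is a type 1 relative of the surgery in \cite{CG1}.

\begin{lem}\label{ends}
Let $Q$ have flat ends, and let $a_\pm$ be nonzero real numbers. The product structure on $Q\times E$ extends over the manifold obtained by collapsing the $t_2$-circles at $s_+=\infty$ and the $t_1$-circles at $s_-=\infty$. It has type 3 along one torus for each corner, and type 1 elsewhere.

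Along $s_+=\infty$, away from the corners, $t_1+s_+/a_+$ is smooth and the extension uses the $B$-field $B_+=a_+dt_2\wedge\alpha_+$. The same holds for the other end, with $(t_1,t_2)$ replaced by $(t_2,-t_1)$.
\end{lem}

\begin{proof}
Put $t_1'=t_1+s_+/a_+$ and $t_2'=t_2+s_-/a_-$. On $Q_+\times E$ we use the coordinates $t_1'$ and $w=\exp(\pm2\pi(z-t_1'))$, with the sign of $a_+$, and adjoin $w=0$. Then
$$w\,dz\wedge e^{B_++i\omega}=\Big(w\,dt_1'\pm\frac{dw}{2\pi}\Big)\wedge e^{i(\omega_++a_+dt_1'\wedge\alpha_+)},$$
which is smooth and nondegenerate at $w=0$. The other end is the same, with $-iz$ in place of $z$.

On a corner let $u_+=it_2'-s_+/a_+$ and $u_-=-it_1'-s_-/a_-$, so that $z=u_++iu_-$. We use the coordinates $w_\pm=\exp(2\pi\operatorname{sgn}(a_\pm)u_\pm)$, which are compatible with the previous ones, and the form $B=a_+dt_2'\wedge\alpha_+-a_-dt_1'\wedge\alpha_-$. The difference $B-B_\pm$ is smooth along the corresponding face. We have
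$$w_+w_-\,dz\wedge e^{B+i\omega}=w_+w_-\big(du_++i\,du_--du_+\wedge du_-\wedge(a_+\alpha_++ia_-\alpha_-)\big)\wedge e^{i\omega_T}.$$
This is smooth. It is nondegenerate of type 3 at $w_+=w_-=0$, because $\alpha_+\wedge\alpha_-\neq0$. All the $B$-fields are closed, and integrability extends from a dense set.
\end{proof}

\section{Singular fibres}\label{singular section}

\subsection{Dehn twists}

\begin{defn}
A \emph{twist region of order $m$} is a family $\sr N\to D$ over a closed disc, symplectically trivialized near the boundary of the fibres, which is a symplectic fibre bundle away from one point of $D$. Its general fibre is a tubular neighbourhood of a Lagrangian 2-sphere $S$, and its monodromy is the $m$-th power of the Dehn twist in $S$.
\end{defn}

By the symplectic Picard--Lefschetz theorem \cite{SeidelLES}, each critical point of $M^\circ$ lies in a twist region of order $\pm1$, which is a ball. The following lemma is based on Kronheimer's and Seidel's observation that a squared Dehn twist is fragile \cite[Section 1]{SeidelLectures}.

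\begin{lem}\label{filling}
Let $\sr N\to D$ be a twist region of order $m$, with fibrewise form $\omega$. If $m$ is even, let $\varphi$ be a harmonic function on $D$, not identically zero. If $m$ is odd, let $\varphi=\Re\Phi$, where $\Phi=(z-z_0)^{1/2}g(z)$, $z_0$ is any interior point, $g$ is holomorphic and $g(z_0)\neq0$. Over a collar of $\del D$, let $\eta$ be a compactly supported, fibrewise closed form with $\int_S\eta=\varphi$.

For all small $\eps>0$ we may replace $\sr N$ by a generalized complex manifold over $D$, with the same boundary, which has the product pair near the boundary of the fibres and fibrewise form $\omega+\eps\eta$ near $\del D$. If $m$ is odd, this manifold is contractible and has one point of type 3. If $m$ is even, it is $S^2\times D^4$ and has type 1.
\end{lem}

\begin{proof}
For $\zeta\in\R^3$, let $Q_\zeta$ be the hyperk\"ahler quotient of $\mathbb H\otimes\R^2$ by $SO(2)$ at level $\zeta$, with its first K\"ahler form \cite{Kronheimer}. We use the following standard properties.
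\begin{itemize}
\item A reflection in $O(2)$ identifies $Q_\zeta$ with $Q_{-\zeta}$, and acts trivially on $Q_0=\mathbb H/\pm1$.
\item For $\zeta\neq0$, $Q_\zeta$ is diffeomorphic to $T^*S^2$, and the sphere has area $\zeta_1$.
\item Over the plane $\zeta_1=0$, the smooth fibres are affine quadrics, symplectomorphic to $T^*S^2$. The monodromy of a half-turn in this plane is a Dehn twist.
\item Over the plane $\zeta_3=0$, the family modulo the reflection is the Poisson manifold $\mathfrak{sl}_2(\C)^*$, with Casimir $(\zeta_1+i\zeta_2)^2$. The form is the real part of the holomorphic symplectic form on the leaves.
\end{itemize}
Fix a shell $\R P^3\times I\subset Q_0$. Trivialize the family near it, for small $\zeta$, invariantly under the reflection, and so that over $\zeta_3=0$ the trivialization comes from $\mathfrak{sl}_2(\C)^*$. On the shell the forms differ from that of $Q_0$ by small exact forms. We cut off their primitives and truncate, obtaining a family $Q'_\zeta$ which is symplectically trivial near the boundary.

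Over the collar of $\del D$, let $(\zeta_2,\zeta_3)$ make $m$ half-turns around a small circle. After rescaling the model, we may embed $Q'_{(0,\zeta_2,\zeta_3)}$ as a neighbourhood of $S$, and extend the family by a product outside it. The result has the same monodromy as $\sr N$, so we may identify the two over the collar. We normalize $\zeta_1$ so that it is still the area of $S$.

Now set $\zeta_1=\eps\varphi$, and extend $\zeta$ to a small map on $D$, defined up to sign if $m$ is odd. In that case we take $\zeta=\eps(\Re\Phi,\Im\Phi,0)$ near $z_0$. The zero set of $\varphi$ has dimension at most one, so a generic extension vanishes nowhere else. We pull back the family $Q'_\zeta$. Over the collar, its form and $\omega+\eps\eta$ are both $O(\eps)$-close to $\omega$ and have the same class, so we may interpolate linearly between them.

Since $\Phi^2$ is a holomorphic coordinate at $z_0$, the total space near the singular fibre and inside the shell is an open subset of $\mathfrak{sl}_2(\C)^*$. It is thus generalized complex, with the given leafwise form. By Lemma \ref{obstruction}, this structure may be joined to the product pair across the shell, because $H^2_c(\R P^3\times I)=0$. For the smooth fibres $H^2_c\cong H^2$, so the obstruction is $-\eps\Delta\varphi=0$, and the lemma applies again. The total space is a bundle over $D$ if $m$ is even. If $m$ is odd it has one Lefschetz point, which kills $S$.
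\end{proof}

\subsection{Mumford fibres}

We recall Mumford's degeneration \cite{Mumford}. It also accounts for the Euler characteristic of the complex structures on $S^6$ \cite{Engel}, and it plays the same role here. Let
$$\Pi(z)=\frac{\log z}{2\pi i}\,I+C(z),$$
where $C$ is a holomorphic $2\times2$ matrix. Over a small disc, the tori $\C^2/(\Z^2+\Pi\Z^2)$, with coordinates $v$, extend to a proper family with smooth total space. It is the quotient by $\Z^2$ of an open set in the toric threefold whose fan is the cone over the standard triangulation of $\R^2$. The form $dz\wedge dv_1\wedge dv_2$ extends to a holomorphic volume form.

The torus $T=\R^2/\Z^2$ acts by real translations, with two fixed points. The action is free off three 2-spheres, whose stabilizers are circles generating $\pi_1T$. The orbit space is the product of a 2-torus and the disc, and the spheres map to a theta graph in the central torus.

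\begin{lem}\label{Mumford}
Give $T\times D^2$ a product symplectic form. There is a compact generalized complex manifold $\sr G$ which agrees near its boundary with $T\times D^2\times E$ and its product pair. It has type 1 off three 2-spheres, and has the following properties.
\begin{enumerate}
\item The quotient of $\pi_1\sr G$ by the $t_2$-circle is $\Z$, generated by the $t_1$-circle. The groups $\pi_1T$ and $\pi_1\del D^2$ map trivially to it.
\item Let $W$ be a 7-manifold containing $T\times D^2\times S^1\times D^2$, which meets $\del W$ in $T\times D^2\times E$, the last disc being bounded by the $t_2$-circle. Replace this part of $\del W$ by $\sr G$. The result bounds a manifold which is simple homotopy equivalent, relative to the rest of $W$, to $W\cup\operatorname{Cone}(T)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Construction.} Consider the flat bundle over $E$ with fibre $\R^2/\Z^2$, with coordinates $x$, whose monodromy is trivial along $t_1$ and is a matrix $\Lambda\in SL_2(\Z)$ of order 6 along $t_2$. Let $m$ be a section over $E\setminus0$ of the associated bundle of real $2\times2$ matrices modulo integer matrices, on which $\Lambda$ acts from the right. It determines a principal $T$-bundle over the $x$-tori, with local fibre coordinates $\theta$ and fibrewise flat connection $\vartheta=d\theta+m\,dx$.

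As $\Lambda-1$ is invertible over $\Z$, the lattice has no coinvariants, so there is a section equal to $(\arg z/2\pi)I$ near 0. The flat vector bundle is orthogonal and has no parallel sections, so its Laplacian is invertible. We may therefore make $m$ harmonic. Then $m=\Re\Pi$ near 0, for some $C$, and we fill in Mumford's fibre using $v=\theta+\Pi x$.

We take the fibrewise form
$$\omega=\vartheta_1\wedge\vartheta_2-\sigma_z,$$
where $\sigma_z$ is an area form on the $x$-torus, of total area $g(z)$. Its periods are $1$, the entries of $m$, and $\det m-g$. They are harmonic if $\Delta g=\Delta\det m$, an equation whose right side is single-valued. Near 0, the function $\det\Im\Pi=\det m-\Re\det\Pi$ is a solution. There is one linear obstruction to finding a global solution of the form $\det\Im\Pi+\Re b(z)$ near 0, with $b$ holomorphic. Adding $i\lambda I$ to $C$ does not change $m$, and changes $\det\Im\Pi$ by $-(\lambda/\pi)\log|z|$ plus a harmonic function. So the obstruction vanishes for some real $\lambda$. We choose such a solution $g$ and add a large positive constant.

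Let $\varrho$ be a nonnegative 2-form of integral one in the variables $\Im v$, supported in $\frac12<|\Im v|<1$. Near the singular fibre we use the closed spinor
$$dz\wedge\exp i\big(dv_1\wedge dv_2-b(z)\varrho\big).$$
It is smooth and nondegenerate, and its fibrewise form is as above. We extend $\sigma_z$ over $E\setminus0$.

In the coordinates $\theta+mx$, a neighbourhood of $x=0$ is a symplectic product $T\times D^2\times E$, where near $z=0$ the disc is $|\Im v|\leq\frac14$. There the spinor above is a closed $B$-transform of the product structure. Let $\sr G$ be the complement of this neighbourhood. Since $H^2(T^4,T)\to H^2(T^4)$ is injective and the periods are harmonic, Lemma \ref{obstruction} makes $\sr G$ generalized complex. We rescale to give $T$ the required area.

We choose the framing of the discs so that the monodromy of the punctured $x$-torus is trivial along $t_1$, and is that of a trefoil knot along $t_2$. Then $\sr G/T$ is the product of $S^1$ and the trefoil exterior. As $T$ has a fixed point, $\pi_1\sr G=\pi_1(\sr G/T)$. The $t_2$-circle is a meridian, and (1) follows.

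\emph{Proof of (2).} The closed manifold $\hat{\sr G}=\sr G\cup(T\times\del D^2\times S^1\times D^2)$ has orbit space $S^1\times S^3$. Divide $S^1$ into arcs $I$ and $I'$, with the singular orbits over $I$. The part over $I'$ is $T\times S^3\times I'$. Cap off the part over $I$ with two copies of $T\times D^4$, obtaining a $T$-manifold with orbit space $S^4$.

The complement of the theta graph in $S^4$ is simply connected, and its $H_2\cong\Z^2$ is generated by spheres linking the edges. The Chern class maps these onto generators of $\pi_1T$, so the free part is 2-connected. The remainder has codimension four. Thus the capped manifold is 2-connected with Euler characteristic 2, and is $S^6$ \cite{KM}. It follows that
$$\hat{\sr G}=\del W_{\sr G},\qquad W_{\sr G}=D^7\cup(T\times D^4\times I')\simeq(T\times S^1)/(T\times I).$$
Over $I'$, the given trivialization of the $T$-bundle along the knot extends over a Seifert surface. Hence it is homotopic to the restriction of the trivialization over $S^3$, and the inclusion of $T\times\del D^2\times S^1\times D^2$ in $W_{\sr G}$ is homotopic to the projection. Gluing in $W_{\sr G}$ therefore has the effect of coning off $T$. The equivalence is simple by the sum theorem for torsion, since $\mathrm{Wh}(\Z)=0$.
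\end{proof}

\section{The model family}\label{model section}

From now on $M=M^\circ\cup(P\times D^2)$ is as in the Main Lemma.

\subsection{Splitting the vanishing cycles}

We need a Lefschetz fibration on $P$ itself whose vanishing cycles fall into two independent families. This is similar to the bisections of \cite{IS}.

\begin{lem}\label{bisection}
Up to deformation, $P$ is the total space of a Weinstein Lefschetz fibration whose fibre $\Sigma$ has connected boundary and whose vanishing cycles are $(v^+_1,\dots,v^+_{k_+},v^-_1,\dots,v^-_{k_-})$, where for each sign there are proper arcs $\beta_i^\pm\subset\Sigma$ such that $\beta^\pm_i$ crosses $v^\pm_i$ once and misses $v^\pm_j$ for $j<i$.
\end{lem}

\begin{proof}
Take any Lefschetz fibration on $P$ \cite{GP}, with vanishing cycles $c_1,\dots,c_n$. They are exact, hence homologically nontrivial, so each crosses some arc once. Stabilize along these arcs, obtaining cycles $v_i^-$, and let $\beta_i^+=\beta_i^-$ be the cocores of the new handles. Using cyclic permutations, we may insert $v_i^-$ just before $c_i$. Now move the $v_i^-$ to the end by Hurwitz moves. This replaces $c_j$ by its image $v_j^+$ under twists in $v^-_j,v^-_{j-1},\dots,v^-_1$, in that order, which has the required property. Finally make the boundary connected by further stabilizations, appending the new cycles and cocores to the second family.
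\end{proof}

\subsection{The core}\label{core section}

Attach a collar to $\Sigma$ and remove $k=k_++k_-+2$ discs from the collar. Call the resulting surface $Z$, and call $Z\setminus\Sigma$ its \emph{planar part}. The boundary of $Z$ consists of the outer circle $d_\infty$ and the \emph{holes} $d^\pm_0,\dots,d^\pm_{k_\pm}$. We orient $d_\infty$ as the boundary of $Z$, and each hole as the boundary of the removed disc. Near each of these circles, $\phi\in S^1$ denotes an angular coordinate.

Choose distinct points $w_\pm$ in the planar part. Regard $d_i^\pm$ and $\beta^\pm_i$ as loops based at $w_\pm$, using paths in the planar part, and let
$$\ell_\pm=d_0^\pm\prod_{i=1}^{k_\pm}\beta^\pm_i\,d^\pm_i\,(\beta^\pm_i)^{-1}(d^\pm_i)^{-1}.$$
We parametrize these loops by $S^1$, in the interior of $Z$ and stationary near $0$. We arrange that they cross each other transversally, away from $w_\pm$.

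Fix a complex structure on $Z$. Choose functions $f^\pm_t:Z\to\C$, for $t\in S^1$, with $|f^\pm_t|\leq1$, as follows.
\begin{itemize}
\item The only zero of $f_t^\pm$ is $\ell_\pm(t)$, and $f^\pm_t$ is a holomorphic coordinate near it. Near a crossing of the loops, $f_t^\pm=w-\ell_\pm(t)$ in a common coordinate $w$.
\item $f^\pm_t$ equals $e^{2\pi i\phi}$ near $d_\infty$, equals $e^{2\pi it}$ near $d_0^\pm$, and equals 1 near the other holes.
\item For $t$ near 0, $f_t^\pm$ equals 1 on $\Sigma$ and is independent of $t$ outside a collar of $d_0^\pm$.
\end{itemize}
To find these, choose $f_0^\pm$ and drag its zero around $\ell_\pm$. The function returns multiplied by a map $Z\to\C^*$ whose class relative to the boundary is dual to $[\ell_\pm]=[d_0^\pm]$. One rotation near $d_0^\pm$ undoes this. Let
$$\sr C=\{(z,w,x,y)\in E\times Z\times\C^2\;:\;xy=f^+_{t_1}(w)\,f^-_{t_2}(w)\}.$$
The projection to $E$ is a submersion except at finitely many \emph{collision points}, where $x=y=0$ and $w=\ell_+(t_1)=\ell_-(t_2)$. The circle acts on $(x,y)$ with weights $(1,-1)$. Put
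$$p=\pi(|x|^2-|y|^2),\qquad\mu_+=\frac{\arg x}{2\pi},\qquad\mu_-=\frac{\arg y}{2\pi}.$$
Near $d_0^+$ let $\mu=-\mu_-$, and near every other hole let $\mu=\mu_+$. Then $\mu_\pm=\pm\mu$ near the holes, except that
\begin{equation}\label{twisted}
\mu_+=\mu+t_1\ \text{ near }d_0^+,\qquad\mu_-=-\mu+t_2\ \text{ near }d_0^-.
\end{equation}
We also write $\mu$ for an orbit of the circle action.

\begin{rem}\label{symmetry}
The two signs are exchanged by the substitution $(z,p,\mu)\mapsto(-iz,-p,-\mu)$. We often give a formula only for the plus sign.
\end{rem}

Fix $p_0>\pi$ and a function $\chi(p)$ which is 0 for $p\leq0$ and 1 for $p\geq p_0$. Choose an invariant 1-form $\lambda$ on $\sr C$ whose value on the generator of the action is $p$, such that
$$\lambda=\begin{cases}
\pm p\,d\mu_\pm&\text{for }\pm p\geq p_0,\\
p\,(d\mu+\chi(p)\,dt_1)&\text{near }d_0^+,\text{ and symmetrically near }d_0^-,\\
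p\,d\mu&\text{near the other holes},\\
p\,(d\mu_+-2\chi(-p)\,d\phi)&\text{near }d_\infty,\\
\pi|x|^2d\mu_++\pi|y|^2d\mu_-&\text{near }x=y=0.
\end{cases}$$
For $z$ near 0 we also ask that $\lambda=p\,d\mu_+$ over $\Sigma$, and that $\lambda$ be independent of $z$ outside the collars of $d_0^\pm$. These conditions are compatible, and can be met by a partition of unity.

Extend the area form of $\Sigma$ to an area form $\sigma$ on $Z$, standard near the boundary and near the crossings. The form $d\lambda$ is positive on the conics $\{z,w\text{ constant}\}$. By Thurston's argument,
$$\omega_0=C\sigma+d\lambda$$
is symplectic on the fibres of $\sr C\to E$ for a large constant $C$. (Near $x=y=0$ it is K\"ahler.)

The part of a fibre with $w\in\Sigma$ and $\pm p>p_0$ is a trivial $\Sigma$-bundle over a half-cylinder, with coordinates $(p,\mu_\pm)$. We replace it, independently of $z$, by the exact Lefschetz fibration with vanishing cycles $v_i^\pm$ \cite{SeidelLES}. We take this to be trivial near $\del\Sigma$, near $|p|=p_0$ and outside the strip $|\mu_\pm|<\frac14$, and flat for $|p|\geq p_1-1$. The form is symplectic if the strip is long enough, that is, if $p_1$ is large. The resulting family is the \emph{core}.

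For $z$ near 0, the part over $\Sigma$ and the strip $|\mu_+|\leq\frac14$ is the fibration of Lemma \ref{bisection}. So these fibres contain a fixed, rescaled copy of $P$.

They also contain a Lagrangian sphere, at the level $p=0$, over each embedded arc from $w_+$ to $w_-$. Let $S_0$ be the sphere over an arc in the planar part. Let $\gamma_1,\dots,\gamma_r$ be free generators of $\pi_1\Sigma$, and let $S_i$ be the sphere over the arc obtained from this one by pushing $w_+$ around $\gamma_i$.

\subsection{The blocks}

For each hole $d$, take a pair of pants with boundary $d$ and two cylindrical ends. Let $N_d\to S^1$ be the mapping torus of an area-preserving Dehn twist in a curve parallel to $d$, with coordinate $\mu$ on the base. The \emph{block} of $d$ is $N_d\times\R$, with the form $\omega_{N_d}+dp\wedge d\mu$, where $\omega_{N_d}$ is induced by the area form. We glue the product of each block with $E$ to the core, using the coordinates $(\phi,p,\mu)$. We also attach a cylindrical end along $d_\infty$. Call the resulting family $\sr X_0\to E$.

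Each fibre of $\sr X_0$ has $2k+1$ cylindrical ends in the surface direction. Let $T_d$ be a torus, with coordinates $(\phi,\mu)$, in the first end of the block of $d$, at a small positive value of $p$.

\subsection{Inserting the singular fibres}\label{insert section}

Choose disjoint small discs $D,D^0,\dots,D^r$ near $0\in E$. We make three modifications.
\begin{enumerate}
\item[(a)] Replace a tubular neighbourhood of each $T_d\times E$ by a copy of $\sr G$.
\item[(b)] Over $D^i$, replace the product of a Weinstein neighbourhood of $S_i$ with the disc by $(S^6)^\circ$, as in Example \ref{sphere example}.
\item[(c)] Replace $U=P\times D$ by $M^\circ$.
\end{enumerate}
For now, (a) is only a smooth operation. In (b) and (c) the fibrewise form $\omega_0$ extends over the new pieces.

The critical points introduced in (b) and (c) lie in twist regions of order $\pm1$. Near a collision point, the family is the pullback of the standard Lefschetz fibration by $\frac14(\ell_+(t_1)-\ell_-(t_2))^2$, so it contains a twist region of order $\pm2$. We denote all these twist regions by $\sr N_j\to D_j$, and take the discs $D_j$ to be disjoint.

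\section{Identifying the total space}\label{topology section}

Resolve the collision points by replacing $\sr C$ with the union of two charts,
$$\{xy'=f^+_{t_1}\}\quad\text{and}\quad\{x'y=f^-_{t_2}\},\qquad\text{glued by }x'y'=1.$$
Each collision point is replaced by an \emph{exceptional sphere}, and its twist region becomes a tubular neighbourhood of this sphere.

Truncate the fibres of $\sr X_0$ to compact manifolds. Their boundaries are divided by the tori at $p=0$ into an upper and a lower face. On the upper face collapse the $t_2$-circles, and on the lower face collapse the $t_1$-circles; these are well defined by \eqref{twisted}. We get a closed manifold $X_0$. Let $X$ be the result of applying (a), (b) and (c) to $X_0$.

\begin{prop}\label{identification}
$X$ is diffeomorphic to $M$, and the exceptional spheres are null-homotopic in $X$.
\end{prop}

\begin{proof}
Let $X_1$ be the result of applying only (a) and (b). We construct a 7-manifold $W$ bounded by $X_1$, and show that it is $U\times I$.

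\emph{Step 1: the manifold $W$.} The hypersurface $|x'|=1$, continued by $p=0$ in the blocks, is a product $N\times E$, where $N$ is the union of $Z\times S^1$ and the truncated $N_d$. The part of the family above it, where $|y'|\leq1$, is independent of $t_2$. We write it as $Y_+\times S^1$, where $Y_+$ fibres over the $t_1$-circle. Likewise the part below is $S^1\times Y_-$. Using $\del D^4=(S^1\times D^2)\cup(D^2\times S^1)$, we form
$$W_0=(Y_+\times D^2)\;\cup\;(N\times D^4)\;\cup\;(D^2\times Y_-).$$
Then $\del W_0=X_0$.

A fibre of $Y_+$ is obtained from $N\times I$ by attaching 2-handles. The first has as its core the disc $g_+=\{x=0\}$, attached along the orbit over $\ell_+(t_1)$. The others have cores $e_j^+$, attached along the $v_j^+$. As $t_1$ varies, each handle sweeps out a 2-handle and a 3-handle of $W_0$. The same holds for $Y_-$. Thus $W_0$ has handles of index at most 3, and $\pi_1\del W_0=\pi_1W_0$.

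Apply Lemma \ref{Mumford}(2) at each $T_d$, and attach a 3-handle along each $S_i$. This gives $W$, with $\del W=X_1$. The $t_2$-circle is null-homotopic outside the copies of $\sr G$, so Lemma \ref{Mumford}(1) and van Kampen's theorem give $\pi_1\del W=\pi_1W$.

\emph{Step 2: the cells of $W$.} Let $K=\Sigma\cup\bigcup e_j^\pm$, taken over $z=0$. It is a spine of $P$. Beyond the twisting annulus, $N_d$ is the product of a pair of pants with a circle homotopic to $\mu d^{\pm1}$. So it is homotopy equivalent to the union of the tori $d\times\mu$ and $T_d$ along this circle. After $T_d$ is coned off, the block amounts to a single 2-cell $c_d$, attached along $\mu d^{\pm1}$. Up to simple homotopy, then, $W$ is obtained from $K$ by adding the following cells:
$$\begin{array}{ll}
\text{dimension 1:}&\mu,\quad\text{the holes }d;\\
\text{dimension 2:}&g_-,\quad c_d;\qquad g_+,\quad\gamma_i\times\mu,\quad d\times\mu;\\
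\text{dimension 3:}&\text{one cell for each }S_i,\quad S^1\times e^\pm_j,\quad S^1\times g_\pm.
\end{array}$$
The cells $g_-$ and $c_d$ cancel the 1-cells. In particular $\pi_1W=\pi_1K$; call this group $\pi$. We compute the boundaries of the 3-cells in the chain complex of $(W,K)$ over $\Z\pi$, modulo $g_-$ and the $c_d$. By a unit we mean an element of $\pm\pi$.

The sphere $S_0$ is $g_+$. For $i\geq1$, the sphere $S_i$ is a unit times $\gamma_i\times\mu$, modulo $g_+$.

For $S^1\times e_j^+$, slide the attaching torus $S^1\times v_j^+$ down to $N$, keeping $\arg x=0$. It arrives at the section $\arg y'=\arg f^+_t(w)$, except that at each zero of $f^+$ it acquires a copy of the disc $g_+$, taken at the corresponding time. The section lies over $\Sigma$, so it contributes only cells $\gamma_i\times\mu$. The zeros come in pairs $(t,w),(t',w)$ of opposite sign, one pair for each point $w\in\beta_i^+\cap v_j^+$. The two discs of a pair differ by $\ell_+|_{[t,t']}\times\mu$. The loop $\ell_+|_{[t,t']}$ is a conjugate of $d_i^+$, which is trivial in $\pi$, so the pair contributes a unit times $d_i^+\times\mu$. By Lemma \ref{bisection}, the boundary of $S^1\times e_j^+$ is a unit times $d_j^+\times\mu$, modulo the $\gamma_i\times\mu$ and the $d_i^+\times\mu$ with $1\leq i<j$.

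Finally, the boundary of $S^1\times g_+$ is $\ell_+\times\mu$. This is $d_0^+\times\mu$, modulo the cells already treated. The same holds with the minus sign.

The boundary matrix is therefore triangular with units on the diagonal, and $K\to W$ is a simple homotopy equivalence.

\emph{Step 3: conclusion.} Let $U'$ be the closure of $\del W\setminus U$. Since $K$ has codimension four in $\del W$, we have $\pi_1U'=\pi$. By duality, $W$ is an $s$-cobordism from $U$ to $U'$ relative to their common boundary. So $U'\cong U$ relative to the boundary, and
$$X=M^\circ\cup U'\cong M^\circ\cup U=M.$$

Project $N$ to the surface, collapse the pairs of pants, and retract the collar onto $\Sigma$. This map extends over the cells above to a retraction $W\to K$, under which each exceptional sphere maps to a point. Since $U'\simeq W\simeq K$, these spheres are null-homotopic in $U'$.
\end{proof}

\begin{rem}
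Each Mumford fibre contributes $2$ to the Euler characteristic, and each Lefschetz point contributes $-1$. So $\chi(X_1)=2k-2(r+1)=2\chi(P)$, as it should be for the double of $U$.
\end{rem}

\section{Harmonic periods}\label{harmonic section}

Let $F$ be the part of a smooth fibre of the core with $w\in Z$ and $|p|\leq p_1$. Let $V=H_2(F)=H^2_c(F)$, with its intersection form $\pair{\cdot,\cdot}$, and let $R\subset V$ be the radical. We have
$$V=H_2(P)\oplus\R S_0\oplus L,\qquad L=H_1(Z)\times\mu.$$
Let $n_\pm\in R$ be the class of $d_0^\pm\times\mu$, oriented by $d\phi\wedge d\mu_\pm$.

After (b) and (c), $V$ is a local system over the complement of the discs $D_j$. Let $\nu_j$ be the class of the sphere in $\sr N_j$. If $\sr N_j$ has even order, the monodromy around $D_j$ is trivial, and we extend $V$ over $D_j$. If it has odd order, the monodromy is the reflection in $\nu_j$, and we extend $V$ over $D_j\setminus z_j$, where $z_j$ is an interior point which we are free to choose. Let $V_0$ be the smallest monodromy-invariant subspace containing the $\nu_j$ of odd order.

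\begin{lem}\label{monodromy}
An invariant subspace which contains one $\nu_j$, of any order, contains $V_0$. We have $n_\pm\in V_0$. The monodromy acts trivially on $V_0^\perp$, and in particular on $R$.
\end{lem}

\begin{proof}
The space $L$ is isotropic and orthogonal to $S_0$, and $S_i=S_0\pm\gamma_i\times\mu$. So $\pair{S_i,S_l}=-2$ for all $i,l$. The sphere of a collision lies over an arc joining the two zeros, so its class is in $\pm S_0+L$ and pairs nontrivially with $S_0$.

The remaining $\nu_j$ are nonzero elements of $H_2(P)$. A nonzero class $\sum y_j^\pm e_j^\pm\in H_2(P)$ meets the level $p=0$ in $\sum y_j^+v_j^+$, which is nonzero in $H_1(\Sigma)$ because each of the two families is independent. As $\del\Sigma$ is connected, the class pairs nontrivially with some $\gamma_i\times\mu$, and hence with some $S_i$. The first claim follows by applying reflections.

The same computation shows that $V_0^\perp\subset L$. The monodromies along $t_1$ and $t_2$ fix $L$, and send $S_0$ to $S_0\pm n_+$ and $S_0\pm n_-$ respectively. The reflections fix $V_0^\perp$. This proves the other claims.
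\end{proof}

Regard $E$ as an orbifold with points of order two at the $z_j$. Let $\sr S$ be the space of smooth sections $u$ of $V^*=H^2(F)$ whose restriction to $R$ is constant. Any constant may occur. The derivative of $u$ takes values in $\operatorname{Ann}R\cong V/R$. Given real constants $c_\pm$, define a symmetric form on $\sr S$ by
$$\sr B(u,u')=\int_E\big(\pair{\del_1u,\del_1u'}+\pair{\del_2u,\del_2u'}\big)\vol\;+\;\sum_\pm c_\pm\,u(n_\pm)\,u'(n_\pm).$$
For $n\in R$, consider the equation
\begin{equation}\label{linear problem}
\sr B(u,u')=u'(n)\qquad\text{for all }u'\in\sr S.
\end{equation}
We call $n$ the \emph{source}. A solution is harmonic, so near $z_j$ it has an expansion
$$u(\nu_j)=\Re\sum_{l=1,3,5,\dots}b_l\,(z-z_j)^{l/2}.$$

\begin{prop}\label{harmonic}
For any $c_\pm$, there are points $z_j$, nonzero real numbers $A_\pm$, and a solution $u$ with source $A_+n_++A_-n_-$, such that
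\begin{enumerate}
\item $b_1\neq0$ at every $z_j$,
\item $u(\nu_j)$ is not identically zero on any disc $D_j$ of even order, and
\item $u(n_+)/A_++u(n_-)/A_->0$.
\end{enumerate}
\end{prop}

\begin{proof}
On sections of $V/R$, which have finite codimension in $\sr S$, $\sr B$ is the form of the elliptic operator $\Delta$. So the problem is Fredholm. By symmetry, it is solvable exactly when every solution with source zero vanishes on $n$.

If we move the $z_j$ by diffeomorphisms which are translations near them, we get a smooth family of such problems on a fixed orbifold. We restrict to an open set of positions on which the space of solutions with source zero has least dimension. There, if a problem is solvable at every position, each of its solutions belongs to a smooth family of solutions. Move a single point $z_j$, and let $\dot u$ be the derivative of such a family at fixed $z$. We make three observations.

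First, suppose $u$ and $u'$ are families with fixed sources $n$ and $n'$. Sections which are flat near $z_j$ may be used in \eqref{linear problem} at all nearby positions, so $\dot u$ is $\sr B$-orthogonal to them. The only singularity of $\dot u$ is the term $-\frac12\Re\big(b_1\dot z_j(z-z_j)^{-1/2}\big)$ in $\dot u(\nu_j)$. Apply Green's formula to $\dot u$ and $u'$ outside a small circle about $z_j$. Since $\pair{\nu_j,\nu_j}=-2$, in the limit we get
\begin{equation}\label{variation}
\dot u(n')=\frac\pi4\,\Re(b_1b_1'\,\dot z_j).
\end{equation}
(Compare the variation of two-valued harmonic functions in \cite{Donaldson}.)

Second, suppose that over an open set of positions the problem with source $n$ is solvable, and $b_1=0$ at $z_j$ for all solutions with source in $\R n$. Then all these solutions vanish on $V_0$. Indeed, $\dot u$ now lies in $\sr S$. It is a solution with source zero, because sections flat near $z_j$ are dense in the energy norm. Its coefficient of order $l-2$ is $\dot b_{l-2}-\frac l2b_l\dot z_j$. By induction on $l$, every $b_l$ vanishes for all these solutions. So $u(\nu_j)=0$ near $z_j$, and the claim follows from analytic continuation and Lemma \ref{monodromy}.

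Third, a solution which vanishes on $V_0$ has source zero. For then $u(n_\pm)=0$, and $du$ is a harmonic 1-form with values in the trivial local system $V_0^\perp/R$. So $du$ is constant, and $\sr B(u,u')$ is the integral of derivatives of single-valued functions.

Now apply \eqref{variation} with $u=u'$ and $n=n'=0$. It gives $b_1=0$ for every solution with source zero. By the second observation these solutions vanish on $n_\pm$. So there are families of solutions $u_\pm$ with sources $n_\pm$. By the second and third observations, the coefficient $b_1$ of $u_\pm$ at $z_j$ cannot vanish on an open set of positions. We may thus assume that all these coefficients are nonzero. Then \eqref{variation} shows that
$$e=u_+(n_-)=u_-(n_+)$$
is not constant, so we may also assume $e\neq0$.

Let $u=A_+u_++A_-u_-$. The quantity in (3) is
$$u_+(n_+)+u_-(n_-)+e\,(A_-/A_++A_+/A_-),$$
which is positive if $A_-/A_+$ is large and has the sign of $e$. Condition (1) excludes finitely many ratios. Condition (2) follows from (1), since otherwise $u$ would vanish on $V_0$.
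\end{proof}

\section{Proving the Main Lemma}\label{assembly section}

We perturb $\omega_0$ to $\omega_0+\eps\omega_1$, where $\omega_1$ has class $u$. We first treat the compact fibres $F$, and then the ends.

\subsection{Boundary values}

The boundary of $F$ consists of a top ($p=p_1$), a bottom ($p=-p_1$), and a side $T^2\times I$ for each component $d$ of $\del Z$. Let $u\in\sr S$, and put $\kappa_\pm=u(n_\pm)$. The restriction of $u$ to $\del F$ is determined by $u|_R$. At $z=0$, represent it by a closed form $\kappa$ near $\del F$ which is pulled back along $p$ near the top and bottom, and is a constant form $\kappa_d\,d\phi\wedge d\mu_+$ near each side.

Using the coordinates $\mu_+$ on the top and $\mu_-$ on the bottom, we regard $\kappa$ as a fibrewise form for every $z$. By \eqref{twisted}, its derivative in $t_1$ is represented by $\pm\kappa_+\,d\phi\wedge d\chi$ on the side $d_0^+$. This form is Poincar\'e dual in $\del F$ to a multiple of an orbit. Twice an orbit bounds in $\del F$, as we see by comparing the copies of $Z$ in the top and bottom along $d_\infty$. The same applies to $t_2$, so $\kappa$ represents $u|_{\del F}$ for all $z$.

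Let $A_\pm$ be real numbers. We extend $\omega_0+\eps\kappa$ to a closed pair near the boundary. On the top, the bottom, and all sides but $d_0^\pm$, we take the product pair. On $d_0^+$ we start with the product pair in the coordinate $\mu$, and modify it as in \eqref{gauge} by
\begin{equation}\label{Xi}
\Xi=-dz\wedge\big(i\,d(\chi p)+i\eps\kappa_+\chi\,d\phi+\eps A_+\chi\,dt_2\big).
\end{equation}
The result is $(C\sigma+d\lambda,0)+\eps(\omega_1,H_1)$, where
\begin{equation}\label{side pair}
\omega_1=\kappa_+\,d\phi\wedge(d\mu+\chi\,dt_1),\qquad H_1=-\kappa_+\,dt_2\wedge d\chi\wedge d\phi-A_+\,d\chi\wedge\vol.
\end{equation}
This agrees with the product pairs on the top and bottom. We treat $d_0^-$ symmetrically.

\subsection{Removing the obstruction}

The obstruction of $\omega_0$ vanishes, because $\omega_0$ is closed on the core, and over regular values the modifications (b) and (c) are locally trivial.

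Write $u$ as the sum of a section which is flat on each $D_j$ and vanishes there on $\nu_j$, and the image of a section $h$ of $V$. Represent the first summand by a fibrewise closed form which equals $\kappa$ near the boundary and vanishes on the $\sr N_j$. Represent $h$ by a compactly supported form. Over $D_j$, we take the latter to be the sum of forms supported outside and inside $\sr N_j$, according to the splitting $V=\nu_j^\perp\oplus\R\nu_j$. Over the interior of $D_j$ only the class of the inner part will matter. Let $\omega_1$ be the total, and let $\sr O$ be its obstruction for the boundary pair above.

\begin{lem}\label{flux}
There are constants $c_\pm$, depending only on the boundary of the family, such that for all $u'\in\sr S$,
$$\int_Eu'(\sr O)\,\vol=\sr B(u,u')-A_+u'(n_+)-A_-u'(n_-).$$
\end{lem}

\begin{proof}
By Lemma \ref{obstruction} and integration by parts, both sides change equally when a section of $V$ is added to $u$ or $u'$. So we may assume that $u$ and $u'$ are represented by forms $\omega_1$ and $\omega_1'$, with boundary values as above, which vanish on the $\sr N_j$. Stokes' theorem on the total space gives
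$$\int_Eu'(\sr O)\,\vol=\int dH_1\wedge\omega_1'=\int H_1\wedge d\omega_1'+\int_\del H_1\wedge\omega_1'.$$
By \eqref{side pair}, the boundary term is $-A_+u'(n_+)-A_-u'(n_-)$. By \eqref{H formula},
$$H_1\wedge d\omega_1'=\vol\wedge(\psi_1\wedge\psi_1'+\psi_2\wedge\psi_2'),$$
where $\psi_i$ is fibrewise closed with class $\del_iu$. The difference $\int_F\psi_1\wedge\psi_1'-\pair{\del_1u,\del_1u'}$ depends only on the restrictions of $\psi_1$ and $\psi_1'$ to $\del F$, and is bilinear in them. These restrictions are $u(n_+)$ and $u'(n_+)$ times one fixed exact form. This gives the term with $c_+$, and $\psi_2$ gives the term with $c_-$.
\end{proof}

Now choose $z_j$, $A_\pm$ and $u$ by Proposition \ref{harmonic}. By Lemma \ref{flux}, $\sr O$ takes values in $R$ and has mean zero. It is smooth on $E$, since over $D_j$ it is the obstruction of the part outside $\sr N_j$. So $\sr O=\Delta h'$ for some $h':E\to R$. We add to $\omega_1$ a compactly supported form of class $h'$, away from the $\sr N_j$. The obstruction then vanishes.

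For small $\eps$, the form $\omega_0+\eps\omega_1$ is fibrewise symplectic outside the $\sr N_j$. By (1) and (2) of Proposition \ref{harmonic}, we may refill each $\sr N_j$ using Lemma \ref{filling}, with $\varphi=u(\nu_j)$. Over $D_j$, the complement of $\sr N_j$ has fibrewise $H^2_c$ equal to $\nu_j^\perp$, so its obstruction vanishes too. We apply Lemma \ref{obstruction} first to these complements and then to the rest of the family. We obtain a generalized complex structure on the family of fibres $F$, with the prescribed pair near the boundary.

\subsection{The ends}

Let $G_\pm(p)$ be a function which vanishes for $\pm p\leq p_1+1$ and equals $\pm p$ for large $\pm p$. Let $0<\delta<1/k$ be small.

On each $N_d$ choose closed 1-forms $\xi_1,\xi_2$ which equal $d\phi$ near $d$ and are constant combinations of $d\phi$ and $d\mu$ on the two ends. We ask that $\xi_i$ have period 1 around the $i$-th end of the pants and period 0 around the other. We add to the symplectic form of the block
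$$\delta(\xi_1-\xi_2)\wedge d\mu\;-\;\delta\,dG_+\wedge(\xi_1+\xi_2)\;+\;\eps\kappa_d\,\xi_2\wedge d\mu.$$
For small $\delta$ and $\eps$ the block remains symplectic, and $T_d$ becomes a symplectic torus with trivial normal bundle. By Lemma \ref{Mumford}, we can perform (a) within generalized complex structures.

On the rest of the core we extend $\eps\kappa$ by translation, and add
$$dG_+\wedge\eta_++dG_-\wedge\eta_-.$$
Here $\eta_\pm$ are closed 1-forms on $Z$ which vanish on $\Sigma$ and are constant multiples of $d\phi$ near the boundary. The period of $\eta_+$ is $-2\delta+\kappa_+/A_+$ on $d_0^+$, and $-2\delta$ on the other holes. The period of $\eta_-$ is $\kappa_-/A_-$ on $d_0^-$, and 0 on the other holes. The added terms do not change $\omega_0\wedge\omega_0$, and do not depend on $\eps$. So the form is symplectic for small $\eps$.

We claim that the blocks and the core now have flat ends, in the direction of $\pm\del_p$. Only the corners need checking. On each cylindrical end of the surface, let $\phi$ have the boundary orientation. There the symplectic form is
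$$dq_1\wedge d\mu_++dq_2\wedge d\phi+\text{const}\cdot d\phi\wedge d\mu_+$$
(with $\mu$ for $\mu_+$ in a block), where $(q_1,q_2)$ ranges over the region above a graph which is linear near both infinities. In a block the two asymptotic directions are
$$(1+O(\delta),\,\delta)\quad\text{and}\quad(-1,\,0),$$
and at $d_\infty$ they are
$$(1,\,-2k\delta+\kappa_+/A_+)\quad\text{and}\quad(-1,\,2+\kappa_-/A_-).$$
In each case they make an angle less than $\pi$ on the side of the region. At $d_\infty$ this follows from Proposition \ref{harmonic}(3). We take $s_\pm$ to be the linear coordinates dual to these two directions. Near the graph, for large $\pm p$, $s_\pm$ differs from $\pm p$ by a function on the surface. Cutting off this function extends $s_\pm$ over the whole end, and we subtract a large constant. This proves the claim.

We apply Lemma \ref{ends}, with $a_\pm=\eps A_\pm$, to the blocks and to the core. The extensions agree on their overlaps, except at the upper end near $d_0^+$ and the lower end near $d_0^-$, where the two product structures differ. Near $d_0^+$ we change the gluing \eqref{twisted}, by an isotopy, to
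$$\mu_+=\mu+t_1+G_+/a_+.$$
By Lemma \ref{ends} this map is smooth at $s_+=\infty$. Write $\varpi=dp+\eps\kappa_+d\phi$. For $p\geq p_0$, the forms of the core and of the block satisfy
$$\omega_{\rm core}-\omega_{\rm block}=\varpi\wedge(dt_1+dG_+/a_+)+\frac{\kappa_+}{A_+}\,dG_+\wedge d\phi=\varpi\wedge dt_1=\Im\Xi.$$
So the two product pairs are still related by \eqref{Xi}. For large $p$, the two $B$-fields of Lemma \ref{ends} differ by
$$a_+\,dt_2\wedge\Big(d\mu_+-d\mu+\frac{\kappa_+}{A_+}d\phi\Big)=dt_2\wedge\varpi-a_+\vol=\Re\Xi.$$
Thus the two extensions coincide. The same holds at $d_0^-$, by Remark \ref{symmetry}.

By Remark \ref{gluing}, we have a generalized complex structure on a closed manifold. It has type 1 except at the points given by Lemma \ref{filling}, the spheres given by Lemma \ref{Mumford}, and the tori given by Lemma \ref{ends}. The manifold is obtained from $X$ by refilling the $\sr N_j$. In view of Proposition \ref{identification}, the Main Lemma is proved. \qed

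\section{Main Lemma implies Main Theorem}\label{final section}

Let $M$ be a closed almost complex 6-manifold, which we may assume connected. By Theorem \ref{Breen}, the Main Lemma applies to $M$. It remains to see that the replacements made there do not change the diffeomorphism type.

By general position, disjoint null-homotopic 2-spheres in a 6-manifold lie in disjoint balls, which may be chosen to avoid finitely many other balls. So each replacement takes place inside its own ball.

Suppose we remove a tubular neighbourhood of a 2-sphere from a ball and reglue it. The result is simply connected. Every diffeomorphism of $S^2\times S^3$ acts by $\pm1$ on each integral homology group, so the Mayer--Vietoris sequence shows that the result is also acyclic.

In every case, then, a ball in $M$ is replaced by a contractible manifold with boundary $S^5$. This is a connected sum with a homotopy 6-sphere, and every homotopy 6-sphere is standard \cite{KM}. The generalized complex manifold of the Main Lemma is therefore diffeomorphic to $M$. \qed

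\begin{rem}
The fragility used in Lemma \ref{filling} is special to Lagrangian 2-spheres. Our method does not address the existence question in dimensions eight and above.
\end{rem}

\end{document}
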